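# Dense range and ancient solutions for the 3D Navier–Stokes equations in the whole space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Bardos–Tartar density property for the unforced Navier–Stokes equations on $\mathbb R^3$. Every divergence-free field of finite energy can be approximated, at any prescribed time, by a smooth solution with compactly supported initial data. Energy is stored in a very elongated oscillating shear flow. Shortly before the final time, a planar instability mixes the passive component of this flow, and the resulting backward cascade creates the target. As a consequence, smooth ancient solutions with finite energy at each time exist on $\mathbb R^3$, and their time slices are dense.

## 1. Introduction

This paper concerns the states that can be reached by solutions of the unforced Navier–Stokes equations
$$
\partial_tu-\Delta u+u\cdot\nabla u+\nabla p=0,\qquad \operatorname{div}u=0,\qquad x\in\mathbb R^3. \tag{1.1}
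$$
Let $H^\infty_\sigma$ be the Fréchet space of real divergence-free fields in $\bigcap_mH^m(\mathbb R^3)$. The solution map $\Phi_T:u(0)\mapsto u(T)$ is continuous on the open set of data in $H^\infty_\sigma$ whose smooth solution exists on $[0,T]$.

Bardos and Tartar [BT] conjectured that the Navier–Stokes solution map, like the heat semigroup, has dense range in the energy space. This cannot follow from parabolicity alone. For the viscous Burgers equation it is false, because $\partial_xu\le1/T$ at time $T$ for all data. Our main result establishes the property for the three-dimensional Cauchy problem.

**Theorem 1.1.** *Let $v\in H^\infty_\sigma$, $T>0$, $m\in\mathbb N$ and $\delta>0$. There is a solution $u$ of (1.1) with the following properties.*

1. *$u\in C([0,T];H^\infty_\sigma)$ and $u(0)\in C_c^\infty(\mathbb R^3)$.*
2. *$\|u(T)-v\|_{H^m}\le\delta$.*

*In particular, the range of $\Phi_T$ is dense in $L^2_\sigma(\mathbb R^3)$ for every $T>0$.*

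**Remark 1.2.**

- The target has arbitrary size, and nothing is assumed about global regularity.
- By weak–strong uniqueness, $u$ is the only Leray solution with its initial data on $[0,T]$.
- We do not treat external forces, bounded domains with no-slip walls, or the plane.

### 1.1. Application to ancient solutions

A solution is *ancient* if it exists for all negative times. On a torus, decaying shear flows are explicit examples. These flows have infinite energy on $\mathbb R^3$, and to our knowledge no nonzero smooth ancient solution on $\mathbb R^3$ with finite energy at each time was known.

**Theorem 1.3.** *The values $u(0)$ of solutions $u\in C((-\infty,0];H^\infty_\sigma)$ of (1.1) are dense in $H^\infty_\sigma$. Moreover, (1.1) has nonzero solutions in $C(\mathbb R;H^\infty_\sigma)$.*

Thus the Liouville theorems and conjectures of [KNSS, AB] cannot dispense with a bound as $t\to-\infty$, even for solutions of finite energy. We do not construct bounded ancient solutions.

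### 1.2. Background and literature

**The Bardos–Tartar problem.** On the two-dimensional torus, Constantin, Foias, Kukavica and Majda [CFKM] proved that backward global solutions are dense in the $H^{-1}$ topology. See [GT] for related equations. Barnes, Liew and Titi [BLT] recently proved density in the energy norm, which settles the two-dimensional periodic problem. The construction in [CFKM] rests on the enstrophy identity and on discreteness of the Stokes spectrum. Neither is available on $\mathbb R^3$. We borrow its quadratic form, but only for a linear equation.

**Mixing and anisotropy.** Luo [L] proved supercritical norm inflation on $\mathbb R^3$ with thin vortex rings. There the dynamics reduces to a planar flow and a passively transported component. Elongation makes the error small, and data prepared from the final time produce a backward cascade. We take this scheme from [L], with a long cylinder in place of the ring. Slow variation in one direction also appears in [CG].

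**Inverse cascades.** The creation of low frequencies by the Reynolds stress of oscillations is due to Bourgain and Pavlović [BP]. It was developed in [CP] and by Palasek [P], who steers solutions close to arbitrarily large shear flows. These cascades take place on the viscous time scale of the oscillations. Here the difficulty is to postpone a cascade by a time that does not depend on the target. The time-integrated stress of an unstable mode, including its second variation, is used by Hou, Qin, Song and Zhang [HQSZ] to prove nonuniqueness.

### 1.3. Outline of construction

Let $\mathcal D_T$ be the closure in $H^\infty_\sigma$ of the range of $\Phi_T$. We shall prove
$$
\mathcal D_\tau\subset\mathcal D_{(1+c_0)\tau}\quad\text{for all }\tau>0,\text{ with an absolute constant }c_0>0. \tag{1.2}
$$

**Step (a): A planar flow and a passive scalar.** A decaying Kolmogorov flow is very large, and therefore unstable, in the distant past. We follow a planar instability. It mixes the remaining velocity component, whose amplitude $M$ is free.

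**Step (b): Backward cascade.** We modulate the instability on a scale $\epsilon^{-1}$ times the wavelength. Once the oscillations have decayed, their stress leaves a prescribed large-scale field.

**Step (c): Finite energy.** We truncate the Kolmogorov flow. If $R$ is its largest Reynolds number, the forward evolution may amplify errors by $e^{cR}$. By allowing the initial data to change, we correct errors at a cost that is only a fixed power of $R$. The truncated flow then has polynomial size, and viscosity removes it in time $O(\log R)$. This is comparable to the time for which it has stored its energy, which gives (1.2).

**Organization of the paper.** Section 2 contains preliminaries, and Section 3 the linear theory. Sections 4, 5 and 6 carry out Steps (a), (b) and (c). Section 7 proves the theorems.

## 2. Preliminaries

### 2.1. Notations

Let $\mathbb P$ be the Leray projection, with symbol $P_k$. For a matrix field $Z$, put $BZ=\mathbb P\operatorname{div}Z$. The symbol $B(k)Z=iP_kZk$ is Lipschitz on $\mathbb R^3$ and has norm at most $|k|$. We write
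$$
f\odot g=f\otimes g+g\otimes f,\qquad \mathcal L_UZ=\partial_tZ-\Delta Z+U\odot BZ .
$$
A divergence-free field $U$ has *error* $S$ if $\partial_tU-\Delta U+B(U\otimes U)=BS$. In that case $U+BZ$ solves (1.1) whenever
$$
\mathcal L_UZ+BZ\otimes BZ=-S. \tag{2.1}
$$
Conversely, suppose $U+z$ solves (1.1) and $z(t_0)=BZ_0$. The solution of $(\partial_t-\Delta)Z=-S-U\odot z-z\otimes z$ with $Z(t_0)=Z_0$ satisfies $BZ=z$, and hence (2.1).

For $M\ge1$, the *Kolmogorov flow*
$$
K=A(t)\sin x_3\;\mathbf e,\qquad A(t)=e^{-t},\qquad \mathbf e=(M,1,0),
$$
is an exact solution of (1.1). Constants may depend on $M$ unless they are called absolute.

### 2.2. Weighted norms

Let $\|f\|_{\mathcal A}$ be the total variation of $\hat f$, normalized to be an algebra norm that dominates $\|f\|_{L^\infty}$. For functions on $(-\infty,t_0]\times\mathbb R^3$ with $t_0\le0$, and for $p\in\{1,2\}$, set
$$
\|f\|_{p,m,s}=\Big\|\langle k\rangle^m\,\|e^{sA}\hat f(\cdot,k)\|_{L^2(-\infty,t_0)}\Big\|_{L^p_k}.
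$$
Let $\|f\|^*_{p,m,s}$ be the same norm with the supremum in time, and put
$$
[Z]_{p,m,s}=\|Z\|_{p,m+2,s}+\|Z\|^*_{p,m+1,s}.
$$
For periodic functions, $L^p_k$ is replaced by $\ell^p$. Young's inequality gives, for $m\ge0$,
$$
\|fg\|_{p,m,s+s'}\le C\|f\|^*_{1,m,s}\|g\|_{p,m,s'}. \tag{2.2}
$$
Let $\mathcal HS(t)=\int_{-\infty}^te^{(t-t')\Delta}S(t')\,dt'$. The function $y=e^{sA}\widehat{\mathcal HS}$ solves $y'+(|k|^2+sA)y=e^{sA}\hat S$, and $A\ge1$. Hence, for $m\in\mathbb R$ and $0<s<s'$,
$$
[\mathcal HS]_{p,m,s}\le C\|S\|_{p,m,s},\qquad \|K\odot z\|_{p,m,s}\le C\|z\|_{p,m,s'}. \tag{2.3}
$$

### 2.3. Forward stability

In this subsection $K$ is the Kolmogorov flow or zero. If $K+W$ solves (1.1), then
$$
\tfrac d{dt}\|W\|_{H^m}^2+\|\nabla W\|_{H^m}^2\le C_m\big(\|W\|_{L^\infty}^2+\|K\|_{W^{m,\infty}}^2\big)\|W\|_{H^m}^2 . \tag{2.4}
$$
So a local solution continues as long as $W\in L^2_tL^\infty_x$. The next lemma uses the Fourier $L^1$ method of Lei and Lin [LL].

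**Lemma 2.1.** *Let $U\in K+C([t_0,t_1];H^4)$ have error $S$. There are $\delta_0,C>0$, depending only on an upper bound for $\|U\|_{L^2_t\mathcal A}$, with the following property. If $BZ_0\in H^4$ and $\|Z_0\|_{\mathcal A}+\|S\|_{L^1_t\mathcal A}\le\delta_0$, then the solution $U+z$ with $z(t_0)=BZ_0$ exists on $[t_0,t_1]$, and*
$$
\|z\|_{L^2_t\mathcal A}\le1,\qquad \|z\|_{L^2_tL^2_x}\le C\big(\|Z_0\|_{L^2}+\|S\|_{L^1_tL^2_x}\big).
$$

*Proof.* Write $z=BZ$ as in (2.1). Since $\|z\|_{\mathcal A}^2\le\|Z\|_{\mathcal A}\|\Delta Z\|_{\mathcal A}$, we have
$$
\tfrac d{dt}\|Z\|_{\mathcal A}+\tfrac12\|\Delta Z\|_{\mathcal A}\le C\|U\|_{\mathcal A}^2\|Z\|_{\mathcal A}+C\|Z\|_{\mathcal A}\|\Delta Z\|_{\mathcal A}+\|S\|_{\mathcal A}.
$$
Gronwall's inequality and a continuity argument give the first bound, and therefore existence. The second bound follows from
$$
\tfrac d{dt}\|Z\|_{L^2}^2+\|\nabla Z\|_{L^2}^2\le C(\|U\|_{\mathcal A}^2+\|z\|_{\mathcal A}^2)\|Z\|_{L^2}^2+2\|S\|_{L^2}\|Z\|_{L^2}.\qquad\square
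$$

**Lemma 2.2.** *Let $u_j,V\in C([\tau/2,\tau];H^\infty_\sigma)$ solve (1.1). If $u_j$ is bounded in $L^2_tL^\infty_x$ and converges to $V$ in $L^2_tL^2_x$, then $u_j(\tau)\to V(\tau)$ in $H^\infty_\sigma$.*

*Proof.* Choose $t_j\in[\tau/2,3\tau/4]$ with $\|u_j(t_j)-V(t_j)\|_{L^2}\to0$. The energy estimate for the difference gives convergence in $L^2$ at time $\tau$. Applying (2.4) for $m=0,1,2,\dots$ on shrinking intervals bounds $u_j(\tau)$ in every $H^m$. Interpolation concludes the proof. $\square$

## 3. The linearized equation

We construct two right inverses of the linearized operator. The first preserves rapid decay in the past.

**Proposition 3.1.** *Let $s>0$. There is $t_*\le0$ such that, for each $t_0\le t_*$, the operator $\mathcal L_K$ has a linear right inverse $\mathcal G_s$ on $(-\infty,t_0]$ with*
$$
[\mathcal G_sS]_{p,m,s}\le C\|S\|_{p,m,2s}\qquad(p\in\{1,2\},\ m\in\mathbb N,\ m\ge1).
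$$
*The constant is independent of $t_0$. The same holds for periodic functions of $(x_2,x_3)$ with periods $10\pi/3$ and $2\pi$.*

The second has a polynomial bound in the Reynolds number $e^T$. On a bounded time interval, let
$$
\|Z\|_{\mathcal Z}=\|Z\|_{L^2H^4}+\|Z\|_{L^\infty H^3}.
$$

**Proposition 3.2.** *There is an absolute constant $N_1$ with the following property. If $T\ge1$, $-T<t_0\le0$ and $|\gamma|\le1$, then $\mathcal L_{\gamma K}$ has a linear right inverse $L^2H^2\to\mathcal Z$ on $[-T,t_0]$, of norm at most $Ce^{N_1T}$.*

No initial condition is imposed in either statement. By taking real parts, we may assume that both operators are real.

### 3.1. Reduction to fibers

We use Squire's decomposition [Sq] for the equation
$$
\partial_tz-\Delta z+B(\gamma K\odot z)=F,\qquad F=BS. \tag{3.1}
$$
It couples only the frequencies $k_n=(k_h,\beta+n)$, $n\in\mathbb Z$, where $k_h\in\mathbb R^2$ and $|\beta|\le\frac12$ are fixed. We call such a set a *fiber*. For $k_h\ne0$ put
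$$
\alpha=|k_h|,\qquad\rho_n=|k_n|,\qquad\mu_n=\rho_n^2-1,\qquad c=\gamma\,\mathbf e\cdot k_h/\alpha ,
$$
and regard $\rho,\mu$ as diagonal operators on $\ell^2(\mathbb Z)$. A divergence-free field is determined by
$$
g_n=\rho_n\hat z_3(k_n)/\alpha,\qquad h_n=\hat z(k_n)\cdot k_h^\perp/\alpha,
$$
and $|\hat z(k_n)|^2=|g_n|^2+|h_n|^2$.

Since $\partial_3^2K=-K$, eliminating the pressure gives
$$
(\partial_t-\Delta)\Delta z_3+\gamma K\cdot\nabla(\Delta+1)z_3=\Delta F_3 .
$$
With $f_n=\rho_n\hat F_3(k_n)/\alpha$, this reads
$$
g'=-\rho^2g+cAJ\mu g+f,\qquad (Jg)_n=\frac{\alpha}{2\rho_n}\Big(\frac{g_{n+1}}{\rho_{n+1}}-\frac{g_{n-1}}{\rho_{n-1}}\Big). \tag{3.2}
$$
The operator $J\mu$ is bounded on each fiber. The operator $J$ is skew-adjoint, and $\|J\|\le2$ because $\alpha\le\rho_n$ and $\max(\rho_n,\rho_{n+1})\ge\frac12$. Pairing (3.2) with $\mu g$ gives
$$
\tfrac12\tfrac d{dt}\langle\mu g,g\rangle+\langle\mu g,g\rangle+\|\mu g\|^2=\operatorname{Re}\langle f,\mu g\rangle . \tag{3.3}
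$$
The other component is passive:
$$
(\partial_t-\Delta+\gamma K\cdot\nabla)h=(F-\gamma z_3\,\partial_3K)\cdot k_h^\perp/\alpha. \tag{3.4}
$$
The transport term in (3.4) is skew-adjoint.

### 3.2. An exponential dichotomy

We use indefinite Lyapunov forms, as in [DK].

**Lemma 3.3.** *Let $G_0$ be the sum of a bounded skew-adjoint operator and a compact operator on $\ell^2(\mathbb Z)$, and let $0<s_1<s_2$. There are $s_*\in(s_1,s_2)$, a norm neighborhood $\mathcal O$ of $G_0$, and a finite-dimensional subspace $E$ with orthogonal projection $\Pi$, such that the following holds for every sufficiently negative $t_*$.*

*If $G\in\mathcal O$, $0\le\rho_n\le|n|+3$, $q\in E$ and $e^{s_*A}f\in L^2\ell^2$, then the problem*
$$
g'=-\rho^2g+AGg+f\quad\text{on }(-\infty,t_*],\qquad\Pi g(t_*)=q,
$$
*has a unique solution with $e^{s_*A}g\in L^2\ell^2$. It satisfies*
$$
\|e^{s_*A}g\|_{L^2\ell^2}\le C\big(\|q\|+\|e^{s_*A}f\|_{L^2\ell^2}\big).
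$$
*If $G_0$ has a real eigenvalue at least $s_2$, then $E\ne0$.*

*Proof.* **Step 1: The form.** By the analytic Fredholm theorem, the spectrum of $G_0$ in $\{\operatorname{Re}\ge s_1\}$ consists of finitely many eigenvalues of finite multiplicity. Choose $s_*$ different from their real parts. Let $P_\pm$ be the Riesz projections of $G_*=G_0-s_*$ for the right and left half-planes, and define $Q_0$ by
$$
\langle Q_0y,y\rangle=\int_0^\infty\big(\|e^{-rG_*}P_+y\|^2-\|e^{rG_*}P_-y\|^2\big)\,dr.
$$
Then $2\operatorname{Re}\langle Q_0G_*y,y\rangle=\|P_+y\|^2+\|P_-y\|^2\ge\frac12\|y\|^2$.

The projection $P_+$ has finite rank, and $e^{rG_0}$ is unitary modulo compact operators. Hence $Q_0+(2s_*)^{-1}$ is compact. Approximate it by a Hermitian matrix $Q_1$ with finitely many nonzero entries, and set $Q=Q_1-(2s_*)^{-1}$. For $G$ near $G_0$ we obtain
$$
2\operatorname{Re}\langle Q(G-s_*)y,y\rangle\ge\tfrac14\|y\|^2,\qquad -2\operatorname{Re}\langle Q\rho^2y,y\rangle\ge-C\|y\|^2 .
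$$
Let $E$ be the positive spectral subspace of $Q$. It consists of finitely supported sequences. Testing the first inequality on an eigenvector proves the last assertion of the lemma.

**Step 2: The boundary value problem.** Put $y=e^{s_*A}g$. Since $A'=-A$, for sufficiently negative $t$ we have
$$
\tfrac d{dt}\langle Qy,y\rangle\ge\|y\|^2-C\|e^{s_*A}f\|^2 . \tag{3.5}
$$
On $[-T,t_*]$ impose $g(-T)\in E$ and $\Pi g(t_*)=q$. Then $\langle Qy,y\rangle$ is nonnegative at $-T$ and at most $C\|q\|^2$ at $t_*$. Integrating (3.5) gives the claimed estimate, uniformly in $T$.

In particular, for $f=0$ the linear map $g(-T)\mapsto\Pi g(t_*)$ is injective on $E$, hence onto. So the boundary value problem is solvable for all $f$ and $q$. A weak limit as $T\to\infty$ gives existence on the half-line. For uniqueness, integrate (3.5) from times $t_j\to-\infty$ at which $y(t_j)\to0$. $\square$

### 3.3. Proof of Proposition 3.1

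Extending $S$ by zero, we may assume $t_0=t_*$.

**Step 1: The fiber estimate.** For $\alpha\le2$, the operators $cJ\mu$ are tridiagonal with uniformly bounded entries. Their off-diagonal entries converge to $\pm c\alpha/2$ as $|n|\to\infty$, uniformly over the fibers. These operators therefore form a precompact family, and every element of its closure is skew-adjoint plus compact.

Cover the closure by finitely many neighborhoods from Lemma 3.3, with $s_1=3s/2$ and $s_2=2s$. Partition the fibers measurably according to this cover, and solve (3.2) with $q=0$.

For $\alpha>2$ we have $\mu\ge3$. We then solve (3.2) forward from $-\infty$ and use (3.3). In both cases we solve (3.4) forward from $-\infty$. Uniformly over the fibers, this gives
$$
\|e^{5sA/4}z\|_{L^2\ell^2}\le C\|e^{2sA}F\|_{L^2\ell^2}.
$$
The fibers with $k_h=0$ matter only in the periodic case. There we take $z_3=0$, and (3.1) is the heat equation.

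**Step 2: Regularity.** By Cauchy–Schwarz in $n$ and integration over the fibers,
$$
\|z\|_{p,-1,5s/4}\le C\|S\|_{p,1,2s}.
$$
Define $Z=\mathcal G_sS=\mathcal H(S-K\odot z)$. The fields $BZ$ and $z$ solve the same heat equation and decay at $-\infty$. Hence $BZ=z$ and $\mathcal L_KZ=S$. Each application of (2.3) to the identity $z=B\mathcal H(S-K\odot z)$ gains one derivative, with an arbitrarily small loss in the weight. Finitely many applications give the estimate. $\square$

### 3.4. Proof of Proposition 3.2

Put $R=e^T$. On each fiber we use the boundary conditions of [CFKM]:
$$
g_n(-T)=0\ \text{ if }\rho_n\ge1,\qquad g_n(t_0)=0\ \text{ if }\rho_n<1.
$$
They imply $\langle\mu g,g\rangle\le0$ at $-T$ and $\langle\mu g,g\rangle\ge0$ at $t_0$. Multiplying (3.3) by $e^{2t}$ and integrating gives
$$
\int_{-T}^{t_0} e^{2t}\|\mu g\|^2\,dt\le\int_{-T}^{t_0} e^{2t}\|f\|^2\,dt .
$$
Thus $\|cAJ\mu g\|_{L^2\ell^2}\le CR^2\|f\|_{L^2\ell^2}$.

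Regard this term as a source in (3.2). Integrate forward when $\rho_n\ge1$ and backward when $\rho_n<1$. This yields $\|g\|_{L^\infty\ell^2}\le CR^4\|f\|_{L^2\ell^2}$. At most two indices have $\rho_n<1$, so this a priori bound also gives existence and uniqueness.

Solve (3.4) with $h(-T)=0$. By Plancherel's theorem,
$$
\|z\|_{L^\infty L^2}\le CR^6\|S\|_{L^2H^2}.
$$
The transform $\hat z(-T)$ is supported in $|k|\le1$. Integrating (3.1) backward in its $g$-component gives
$$
|\hat z(-T,k)|\le R|k|\int_{-T}^{t_0}\big|\hat S-\gamma\widehat{K\odot z}\big|(t,k)\,dt .
$$
Set $\hat Z(-T,k)=-i\hat z(-T,k)\otimes k/|k|^2$. Then $BZ(-T)=z(-T)$. Moreover $Z(-T)$ is band-limited, and its $L^2$ norm is at most $CR^9\|S\|_{L^2H^2}$.

Now solve $(\partial_t-\Delta)Z=S-\gamma K\odot z$ forward from this value. We get $BZ=z$, so $\mathcal L_{\gamma K}Z=S$. Three applications of maximal regularity for the heat equation bound $Z$ in $\mathcal Z$. Each costs an absolute power of $R$. $\square$

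## 4. The approximate solution

In this section the space variable is called $\eta$. Functions depend only on $(\eta_2,\eta_3)$, with periods $10\pi/3$ and $2\pi$, and $\langle\cdot\rangle$ denotes their mean. Let $K^1$ be the Kolmogorov flow with $M=1$.

**Proposition 4.1.** *There are $\sigma,b_0>0$ and real solutions $K^1+W(b)$ of (1.1), defined for $t\in\mathbb R$ and $|b|<b_0$, with the following properties.*

1. ***Decay:*** *$W(b)=\sum_{j\ge1}b^jW_j$, each $W_j$ has mean zero, and*
$$
\|W_j(t)\|_{H^{12}}\le Cb_0^{-j}e^{-\sigma A(t)}\min(1,e^{-t/4}).
$$
2. ***Stress:*** *the matrix*
$$
\mathcal R(b)=\int_{\mathbb R}\big\langle K^1\odot W(b)+W(b)\otimes W(b)\big\rangle\,dt
$$
*satisfies $\mathcal R(b)=b^2\mathcal R_2+O(b^3)$ with $(\mathcal R_2)_{11}<0$.*

*Proof.* **Step 1: An unstable mode.** Take the fiber $k_h=(0,3/5)$, $\beta=0$, for which $c=1$. We follow Meshalkin and Sinai [MS]. With $d_n=\mu_ng_n/\rho_n$, the equation $J\mu g=\frac12\alpha\lambda g$ becomes
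$$
a_nd_n=d_{n+1}-d_{n-1},\qquad a_n=\lambda\rho_n^2/\mu_n .
$$
Here $a_0=-9\lambda/16$, $a_1=34\lambda/9$ and $a_2=109\lambda/84$.

For $\lambda>0$ and $n\ge1$ we have $a_n>\lambda$. The continued fractions $r_n=1/(a_n+r_{n+1})$ therefore converge, depend continuously on $\lambda$, and satisfy $r_nr_{n+1}\le(1+\lambda^2)^{-1}$. Put
$$
d_0=1,\qquad d_n=(-1)^nr_1\cdots r_n,\qquad d_{-n}=(-1)^nd_n\qquad(n\ge1).
$$
This sequence decays geometrically, and it solves the recursion if $r_1=9\lambda/32$. At $\lambda=\frac12$ we have $r_1>(a_1+a_2^{-1})^{-1}>\frac14>\frac9{64}$. At $\lambda=2$ we have $r_1<\frac12<\frac9{16}$. So $J\mu$ has a positive eigenvalue.

Lemma 3.3 with $f=0$ and $q\ne0$ gives a nonzero solution $g$ of (3.2). Solve (3.4) forward from $-\infty$, take the real part of the resulting field, and continue it forward in time. We obtain a solution $W_1$ of the linearized equation. As in Section 3.3, there is $\sigma>0$ such that all its derivatives are $O(e^{-\sigma A})$ as $t\to-\infty$.

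**Step 2: The nonlinear family.** On $(-\infty,t_*]$ define
$$
W_j=-B\mathcal G_\sigma\sum_{i=1}^{j-1}W_i\otimes W_{j-i}\qquad(j\ge2),
$$
and continue these fields forward by the same linear equations. We measure them in the norm
$$
\|w\|_{1,12,\sigma}+\|w\|^*_{1,12,\sigma}+\sup_{t\ge t_*}e^{t/4}\|w(t)\|_{H^{12}}.
$$
For $t\le t_*$, use (2.2) and Proposition 3.1. For $t\ge t_*$, use the $H^{12}$ energy estimate, noting that $K^1$ decays exponentially and that all nonzero frequencies have squared length at least $9/25>1/4$. This gives $\|W_j\|\le C\sum_i\|W_i\|\|W_{j-i}\|$. Hence the norms grow at most geometrically, which proves (1).

**Step 3: The sign of the stress.** The linear term of $\mathcal R$ vanishes, because $W_1$ has zero mean in $\eta_2$.

The first component $\Theta=A\sin\eta_3+\theta$ of $K^1+W(b)$ is a passive scalar. Let $\mathcal Q(f)=\langle|\nabla f|^2-f^2\rangle$. Since $\sin\eta_3$ lies in the kernel of this form, $\mathcal Q(\Theta)=\mathcal Q(\theta)$. Thus $Y=\langle\Theta^2-A^2\sin^2\eta_3\rangle$ satisfies
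$$
Y'=-2Y-2\mathcal Q(\theta),\qquad Y(\pm\infty)=0.
$$
Integrating in time, we find
$$
(\mathcal R_2)_{11}=-\int_{\mathbb R}\mathcal Q(\theta_1)\,dt,
$$
where $\theta_1$ is the first component of $W_1$. It solves
$$
(\partial_t-\Delta+A\sin\eta_3\,\partial_2)\theta_1=-A\cos\eta_3\,(W_1)_3. \tag{4.1}
$$

The reflection $\eta_3\mapsto\pi-\eta_3$ acts by $g_n\mapsto(-1)^ng_{-n}$ and preserves (3.2). The odd part of $g$ vanishes at $n=0$, so the form $\langle\mu g,g\rangle$ is positive definite on it. By (3.3), $e^{2t}$ times this form is nonincreasing, and it tends to zero at $-\infty$. Hence the odd part is zero.

So $(W_1)_3$ is even under the reflection. By (4.1), $\theta_1$ is nonzero and odd. Its frequencies are therefore $(\pm\frac35,n)$ with $n\ne0$, and $\mathcal Q(\theta_1)\ge\frac9{25}\langle\theta_1^2\rangle$. This proves (2). $\square$

Let $\Lambda=\operatorname{diag}(M,1,1)$. Since the first component is passive, $\Lambda(K^1+W(b))=K+\Lambda W(b)$ is also a solution. For real $a\in C_c^\infty(\mathbb R^3)$ and $M>\max(1,\|a\|_{L^\infty}/b_0)$, define
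$$
W^0(t,\eta,X)=\Lambda W\big(a(X)/M\big)(t,\eta),\qquad \mathcal R_{a,M}(X)=\Lambda\,\mathcal R\big(a(X)/M\big)\,\Lambda .
$$
Both are smooth and compactly supported in $X$. By Proposition 4.1,
$$
\mathcal R_{a,M}\longrightarrow(\mathcal R_2)_{11}\,a^2\,e_1\otimes e_1\quad\text{in }C_c^\infty\text{ as }M\to\infty. \tag{4.2}
$$

Let the subscript $\eta$ indicate that an operator acts in $\eta$ only. Put $Z^0=-\mathcal H_\eta(K\odot W^0+W^0\otimes W^0)$. Then
$$
\partial_tZ^0-\Delta_\eta Z^0+K\odot W^0+W^0\otimes W^0=0,\qquad W^0=B_\eta Z^0 . \tag{4.3}
$$
The field $Z^0$ is $O(e^{-\sigma A})$ as $t\to-\infty$, and $Z^0+\mathcal R_{a,M}$ decays exponentially as $t\to+\infty$. These bounds hold in $H^{12}_\eta$, together with all derivatives in $X$.

## 5. Growth of the large-scale flow

For a profile $f(t,\eta,X)$ write $f^\epsilon(t,x)=f(t,x,\epsilon x)$. Given $t_0$ and $\tau>0$, put
$$
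t_1=t_0+\tau\epsilon^{-2},\qquad W_\epsilon(t,x)=\epsilon^{-1}W(t_0+\epsilon^{-2}t,\epsilon^{-1}x).
$$
The map $W\mapsto W_\epsilon$ is the Navier–Stokes scaling. The main result of this section produces the target with a solution of infinite energy.

**Proposition 5.1.** *Fix $a,M$ as above, and suppose that $V(t)=\Phi_t(-B\mathcal R_{a,M})$ exists on $[0,\tau]$. Let $\delta_1>0$. For every sufficiently negative $t_0$, and then every sufficiently small $\epsilon$, there is a solution $K+W$ of (1.1) on $(-\infty,t_1]$ with the following properties.*

1. *$\|W\|^*_{1,4,\sigma/3}\le\delta_1$ on $(-\infty,t_0]$.*
2. *$\|W(t)\|_{H^4}\le C\epsilon^{-3/2}e^{-\sigma A(t)/3}$ for $t\le t_1$, and $\int_{t_0}^{t_1}\|W\|_{L^\infty}^2\,dt\le C$.*
3. *$W_\epsilon\to V$ in $L^2([\tau/2,\tau]\times\mathbb R^3)$ as $\epsilon\to0$.*

*The constant $C$ is independent of $\epsilon$.*

### 5.1. Two-scale estimates

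If $f=\sum_nf_n(t,X)e^{in\cdot\eta}$, then
$$
\widehat{f^\epsilon}(k)=\sum_n\epsilon^{-3}\hat f_n\big((k-n)/\epsilon\big).
$$
For our profiles, $f^\epsilon$ is therefore $O(1)$ in the Fourier $L^1$ norms and $O(\epsilon^{-3/2})$ in the $L^2$ norms. We also have $|B(n+\epsilon q)-B(n)|\le C\epsilon|q|$, including at $n=0$. Hence
$$
Bf^\epsilon-(B_\eta f)^\epsilon\quad\text{and}\quad\Delta f^\epsilon-(\Delta_\eta f)^\epsilon \tag{5.1}
$$
are $O(\epsilon)$ and $O(\epsilon^{-1/2})$ in these two types of norm. They inherit the time decay of $f$. We need these bounds with at most four derivatives, for which $H^{12}_\eta$ regularity suffices.

**Lemma 5.2.** *Let $K$ be the Kolmogorov flow or zero. Let $Z^0$ solve (4.3) for $t\ge t_0$, be periodic in $\eta$, and have fixed compact support in $X$. Suppose that, for some $\mathcal R\in C_c^\infty(\mathbb R^3)$, the field $Z^0+\mathcal R(X)$ decays exponentially in $H^{12}_\eta$ together with all derivatives in $X$.*

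*Let $v\in H^\infty_\sigma$, and suppose that $V(t)=\Phi_t(v-B\mathcal R)$ exists on $[0,\tau]$. Consider the data*
$$
W(t_0)=\epsilon v(\epsilon x)+B\big(Z^{0,\epsilon}(t_0)+Y_0\big),
$$
*where $BY_0\in H^4$, $\|Y_0\|_{\mathcal A}\le C\epsilon$ and $\|Y_0\|_{L^2}\le C\epsilon^{-1/2}$. For small $\epsilon$, the solution $K+W$ exists on $[t_0,t_1]$, and $\int_{t_0}^{t_1}\|W\|^2_{L^\infty}\,dt\le C$. Moreover, $W_\epsilon\to V$ in $L^2([\tau/2,\tau]\times\mathbb R^3)$.*

*Proof.* Set
$$
Z^\flat=(Z^0+\mathcal R)^\epsilon,\qquad V^\flat(t,x)=\epsilon V\big(\epsilon^2(t-t_0),\epsilon x\big),\qquad U=K+BZ^\flat+V^\flat.
$$
Then $K(t_0)+W(t_0)=U(t_0)+BY_0$. Since $\|V^\flat\|_{\mathcal A}\le C\epsilon$, the norm $\|U\|_{L^2_t\mathcal A}$ is bounded uniformly in $\epsilon$. The error of $U$ is
$$
S=\mathcal L_KZ^\flat+BZ^\flat\otimes BZ^\flat+V^\flat\odot(K+BZ^\flat).
$$
The profile $Z^0+\mathcal R$ also solves (4.3). So (5.1) and the exponential decay give $\|S\|_{L^1_t\mathcal A}\le C\epsilon$ and $\|S\|_{L^1_tL^2_x}\le C\epsilon^{-1/2}$.

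Lemma 2.1 yields a solution $U+z$ with $\|z\|_{L^2_t\mathcal A}\le1$ and $\|z\|_{L^2_tL^2_x}\le C\epsilon^{-1/2}$. After rescaling, $\|z_\epsilon\|_{L^2_tL^2_x}\le C\epsilon$. Finally, $(BZ^\flat)_\epsilon$ is exponentially small on $[\tau/2,\tau]$. $\square$

### 5.2. Proof of Proposition 5.1

Put $s=\sigma/3$. On $(-\infty,t_0]$ the field $K+BZ^{0,\epsilon}$ has error
$$
S=\mathcal L_KZ^{0,\epsilon}+BZ^{0,\epsilon}\otimes BZ^{0,\epsilon}.
$$
By (4.3) and (5.1),
$$
\|S\|_{1,4,2s}\le C\epsilon,\qquad\|S\|_{2,4,2s}\le C\epsilon^{-1/2}.
$$
Since $Z^0$ decays like $e^{-\sigma A}$, the norm $\|BZ^{0,\epsilon}\|^*_{1,4,s}$ tends to zero as $t_0\to-\infty$, uniformly in $\epsilon\le1$.

Consider the equation
$$
Y=-\mathcal G_s\big(S+BZ^{0,\epsilon}\odot BY+BY\otimes BY\big).
$$
By (2.2) and Proposition 3.1, for sufficiently negative $t_0$ and small $\epsilon$ the right-hand side is a contraction on a ball $[Y]_{1,4,s}\le C\epsilon$. The same estimates with $p=2$ show that the iterates, and hence the fixed point, satisfy $[Y]_{2,4,s}\le C\epsilon^{-1/2}$.

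By (2.1), the field $W=B(Z^{0,\epsilon}+Y)$ gives a solution $K+W$ on $(-\infty,t_0]$. It satisfies (1) and the pointwise bound in (2). Continue it with Lemma 5.2, taking $v=0$ and $Y_0=Y(t_0)$. The $H^4$ bound on $[t_0,t_1]$ follows from (2.4). $\square$

## 6. Stability under truncation

We now replace $K+W$ by a solution of finite energy.

**Proposition 6.1.** *There is an absolute constant $c_0>0$ with the following property. For all $a,M,\tau$ as in Proposition 5.1,*
$$
\Phi_\tau(-B\mathcal R_{a,M})\in\mathcal D_{(1+c_0)\tau}.
$$

*Proof.* Let $W$ be given by Proposition 5.1, with $\delta_1$ and $t_0$ chosen in Step 1. Set
$$
T=-t_0+2c_0\tau\epsilon^{-2},\qquad R=e^T,\qquad I=[-T,t_1].
$$
In this proof, $\lesssim$ hides constants and fixed powers of $\epsilon^{-1}$. Any such factor is at most $R$ for small $\epsilon$. All exponents of $R$ will be absolute, and in particular independent of $c_0$, $a$ and $M$.

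**Step 1: Right inverses on $I$.** We claim that there is an absolute constant $N\ge2$ such that $\mathcal L_U$ has a right inverse $L^2(I;H^2)\to\mathcal Z$ of norm at most $R^N$, for each of the backgrounds
$$
U=\gamma K\quad(|\gamma|\le1),\qquad U=K+\vartheta W\quad(0\le\vartheta\le1). \tag{6.1}
$$

On $[-T,t_0]$ the first case is Proposition 3.2. In the second case, let $Z'$ solve $\mathcal L_KZ'=S$ by that proposition, and extend it by zero to $t<-T$. We then solve
$$
Z''=-\vartheta\,\mathcal G_{\sigma/6}\big(W\odot B(Z'+Z'')\big).
$$
By (2.2), $\|W\odot f\|_{2,2,\sigma/3}\le C\delta_1\|f\|_{L^2H^2}$. So if $\delta_1$ is small and $t_0$ is sufficiently negative, a Neumann series gives $[Z'']_{2,2,\sigma/6}\le C\|Z'\|_{\mathcal Z}$. The sum $Z=Z'+Z''$ solves $\mathcal L_UZ=S$ on $[-T,t_0]$.

On $[t_0,t_1]$ we solve the Cauchy problem. There $\int\|U\|_{L^\infty}^2dt\le C$, so the energy estimate gives
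$$
\|Z\|_{L^2H^1}\lesssim\|Z(t_0)\|_{L^2}+\|S\|_{L^2L^2}.
$$
Also $\|U\|_{L^\infty W^{2,\infty}}\lesssim1$ on this interval, so maximal regularity upgrades the bound to $\mathcal Z$. This proves the claim.

We now fix
$$
\ell=R^{4N},\qquad L=\ell^9,\qquad L_\parallel=L^{12},\qquad c_0=\frac1{1200N}.
$$

**Step 2: An elongated shear flow.** Let $\chi_0$ be an even Schwartz function with $\chi_0(0)=1$ and with nonnegative, compactly supported Fourier transform. Let $\chi$ be $\chi_0$ dilated by $L_\parallel$ along $\mathbf e$ and by $L$ in the two orthogonal directions. Then $|\chi|\le1$ and $|\nabla^j\chi|\le C_jL^{-j}$. Define
$$
\phi=e^{t\Delta}(\chi\sin x_3),\qquad K_\chi=\mathbb P(\phi\,\mathbf e).
$$
The spectrum of $\phi$ lies within $C/L$ of $\pm e_3$, so $\phi$ is defined for all $t$. On this spectrum $|\mathbf e\cdot k|\le C/L_\parallel$.

For $t\in I$ we have $|t|\le L$, so Bernstein's inequalities give, for $1\le p\le\infty$,
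$$
\|\phi\|_{L^p}\le Ce^{-t}(L^2L_\parallel)^{1/p},\qquad \|\mathbf e\cdot\nabla\phi\|_{L^p}+\|K_\chi-\phi\,\mathbf e\|_{L^p}\le CL_\parallel^{-1}\|\phi\|_{L^p}.
$$
Moreover, $|e^{-t(|k|^2-1)}-1|\le C|t|/L$ on the spectrum. Hence
$$
\|K_\chi-\chi K\|_{W^{2,\infty}}\lesssim R/L,\qquad\|K_\chi(t)\|_{H^2}\le Ce^{-t}L^7. \tag{6.2}
$$

The field $K_\chi$ solves the heat equation, so it has error $S_0=\nabla\Delta^{-1}(K_\chi\cdot\nabla K_\chi)$. Every term of $K_\chi\cdot\nabla K_\chi$ contains either a derivative along $\mathbf e$ or the factor $K_\chi-\phi\,\mathbf e$. Since $S_0$ is band-limited and $L^{6/5}\subset\dot H^{-1}$, we obtain
$$
\|S_0\|_{H^2}\le C\|K_\chi\cdot\nabla K_\chi\|_{L^{6/5}}\le CR^2\frac{(L^2L_\parallel)^{5/6}}{L_\parallel}=CR^2\ell^{-3}. \tag{6.3}
$$

**Step 3: Truncating the perturbation.** Write $W=BZ_W$, where $Z_W=-\mathcal H(K\odot W+W\otimes W)$. By Proposition 5.1(2), both $W$ and $Z_W$ are $\lesssim1$ in $L^\infty(I;H^4)$.

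Among the disjoint shells $\Sigma_j=\{j\ell^5<|x|<(j+1)\ell^5\}$, $1\le j\le\ell^2$, there is one with
$$
\|W\|_{L^2(I;H^2(\Sigma_j))}\lesssim\ell^{-1}.
$$
Let $\zeta(x)=\zeta_j(x/\ell^5)$, where $0\le\zeta_j\le1$ has uniformly bounded derivatives, equals $1$ on $|x|\le j$, and vanishes on $|x|\ge j+1$. Then $\zeta$ is supported in $|x|\le2\ell^7$, and $\|\zeta_j\|_{H^7}\le C\ell^3$. Since the symbol of $B$ is Lipschitz, the commutator $D=[B,\zeta]Z_W$ satisfies
$$
\|D\|_{H^4}\le C\big\|\langle k\rangle^4|k|\hat\zeta\big\|_{L^1}\|Z_W\|_{H^4}\lesssim\ell^{-2}.
$$

Our approximate solution is
$$
\tilde u=K_\chi+B(\zeta Z_W)=K_\chi+\zeta W+D.
$$
Its error is
$$
S=S_0-[\Delta,\zeta]Z_W+(K_\chi-K)\odot\zeta W+(\zeta^2-\zeta)W\otimes W+(K_\chi+\zeta W)\odot D+D\otimes D.
$$
On $|x|\le4\ell^7$, (6.2) gives $\|K_\chi-K\|_{W^{2,\infty}}\lesssim R\ell^{-2}$. The fourth term is supported in $\overline{\Sigma_j}$. Together with (6.3), these facts give $\|S\|_{L^2H^2}\lesssim\ell^{-1}$. Hence
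$$
\|S\|_{L^2(I;H^2)}\le R^{1-4N}. \tag{6.4}
$$

**Step 4: A right inverse for $\mathcal L_{\tilde u}$.** For $y\in\mathbb R^3$ set
$$
U_y=K+\zeta(y)W\quad\text{if }|y|\le3\ell^7,\qquad U_y=\chi(y)K\quad\text{otherwise}.
$$
Round the coefficients to finitely many values, with error at most $\ell^{-1}$. Each $U_y$ has the form (6.1), and its right inverse $\mathcal G^y$ from Step 1 depends measurably on $y$. By the preceding bounds,
$$
\sup_{y\in\mathbb R^3,\ t\in I}\|\tilde u-U_y\|_{W^{2,\infty}(\{|x-y|\le\ell\})}\lesssim R/\ell. \tag{6.5}
$$

Choose a real $\psi\in C_c^\infty(\{|x|<\ell\})$ with $\|\psi\|_{L^2}=1$ and $\|\nabla^j\psi\|_{L^2}\le C_j\ell^{-j}$. Put $\psi_y=\psi(\cdot-y)$. For a family $f=(f_y)$ define
$$
\mathcal Jf=\int\psi_yf_y\,dy.
$$
By Cauchy–Schwarz, $\mathcal J:L^2_yH^m\to H^m$ is bounded. So is the map $S'\mapsto(\psi_yS')_y$ from $H^m$ to $L^2_yH^m$, and $\mathcal J(\psi_yS')=S'$.

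Let $\tilde f$ be the Fourier transform of $f$ in both $x$ and $y$. Up to a constant,
$$
\widehat{\mathcal Jf}(k)=\int\hat\psi(\xi)\,\tilde f(k-\xi,\xi)\,d\xi.
$$
Using $|B(k)-B(k-\xi)|\le C|\xi|$, Cauchy–Schwarz in $\xi$, and the analogous bound for $\Delta$, we find
$$
\|[B,\mathcal J]f\|_{H^2}+\|[\Delta,\mathcal J]f\|_{H^2}\le C\ell^{-1}\|f\|_{L^2_yH^3}. \tag{6.6}
$$

Given $S'\in L^2(I;H^2)$, let $Z_y=\mathcal G^y(\psi_yS')$ and $Z=\mathcal J(Z_y)$. Then $\|Z\|_{\mathcal Z}\le CR^N\|S'\|_{L^2H^2}$, and
$$
\mathcal L_{\tilde u}Z-S'=-[\Delta,\mathcal J](Z_y)+\tilde u\odot[B,\mathcal J](Z_y)+\mathcal J\big((\tilde u-U_y)\odot BZ_y\big).
$$
By (6.5) and (6.6), the right-hand side has $L^2H^2$ norm $\lesssim R^{N+1}\ell^{-1}\|S'\|_{L^2H^2}$. For small $\epsilon$ this is at most $\frac12\|S'\|_{L^2H^2}$. A Neumann series gives an exact right inverse $\mathcal G$ of $\mathcal L_{\tilde u}$, of norm at most $CR^N$.

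**Step 5: Conclusion.** We have $\|BZ\otimes BZ'\|_{L^2H^2}\le C\|Z\|_{\mathcal Z}\|Z'\|_{\mathcal Z}$. By (6.4), the map
$$
Z\mapsto-\mathcal G(S+BZ\otimes BZ)
$$
is therefore a contraction on the ball $\|Z\|_{\mathcal Z}\le R^{2-3N}$. Its fixed point gives a solution $u=\tilde u+BZ$ of (1.1) in $L^\infty(I;H^2)$. By (2.4), this solution takes values in $H^\infty_\sigma$ for $t>-T$.

The rescaled solution $u_\epsilon$ is defined on $[-2c_0\tau,\tau]$. Starting it at time $-c_0\tau$ shows that $u_\epsilon(\tau)\in\mathcal D_{(1+c_0)\tau}$.

For $t\ge t_0+\frac12\tau\epsilon^{-2}$, (6.2) gives
$$
\|K_\chi(t)\|_{H^2}\le CR^{252N}e^{-\tau\epsilon^{-2}/2}\le Ce^{-0.08\,\tau\epsilon^{-2}},
$$
because $504Nc_0=0.42$. The fields $D$ and $BZ$ are also exponentially small in $H^2$. So on $[\tau/2,\tau]$,
$$
u_\epsilon=\zeta(x/\epsilon)\,W_\epsilon+o(1)\quad\text{in }L^\infty H^2 .
$$
The cutoff $\zeta(x/\epsilon)$ tends to $1$ locally uniformly. By Proposition 5.1, $u_\epsilon$ is bounded in $L^2_tL^\infty_x$ and converges to $V$ in $L^2_tL^2_x$ on this interval. Lemma 2.2 gives $u_\epsilon(\tau)\to V(\tau)$ in $H^\infty_\sigma$. $\square$

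## 7. Proof of the main theorems

### 7.1. Proof of Theorem 1.1

Fix $\tau>0$. Let $\mathcal N$ be the set of $v\in H^\infty_\sigma$ such that either $\Phi_\tau v$ is undefined or $\Phi_\tau v\in\mathcal D_{(1+c_0)\tau}$. This set is closed, because $\Phi_\tau$ is continuous on an open domain. We show that $\mathcal N=H^\infty_\sigma$ by a saturation argument, in the spirit of [AS].

**Step 1: Removing the sign.** Let $\xi\ne0$ and $\varphi\in C_c^\infty$. We claim that $B(\varphi\,\xi\otimes\xi)$ is a limit in $H^\infty_\sigma$ of fields $B(a^2\xi\otimes\xi)$ with $a\in C_c^\infty$.

Take a cutoff equal to $1$ on a ball centered at the origin that contains $\operatorname{supp}\varphi$. Let $\chi_r$ be this cutoff dilated by $r\ge1$ along $\xi$. For $C_0>\|\varphi\|_{L^\infty}$, the function $a=\chi_r\sqrt{C_0+\varphi}$ satisfies $a^2=\varphi+C_0\chi_r^2$. The field $B(\chi_r^2\,\xi\otimes\xi)$ is $O(r^{-1/2})$ in every $H^m$, which proves the claim.

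**Step 2: A linear space of targets.** By Proposition 6.1 and (4.2), $\mathcal N$ contains $B(a^2e_1\otimes e_1)$ for all $a\in C_c^\infty$. By Step 1, it contains the linear space
$$
\mathcal V=\{B(\varphi\,e_1\otimes e_1):\varphi\in C_c^\infty\}.
$$
Thus the closed set $\mathcal N'=\{v:v+\mathcal V\subset\mathcal N\}$ contains $0$.

**Step 3: All directions.** Let $n$ be a unit vector with $0<|n_1|<1$, and put $\xi=P_ne_1$. Take $K=0$, $t_0=0$ and $a\in C_c^\infty$. The solution of (4.3) with
$$
Z^0(0)=a(X)\sin(n\cdot\eta)\,e_1\otimes e_1
$$
has $W^0=n_1e^{-t}a(X)\cos(n\cdot\eta)\,\xi$, since $\xi\cdot n=0$. It satisfies the hypotheses of Lemma 5.2 with
$$
\mathcal R=\int_0^\infty\langle W^0\otimes W^0\rangle\,dt=\tfrac14n_1^2a^2\,\xi\otimes\xi.
$$
For $v\in\mathcal N'$ and $w\in\mathcal V$, the data
$$
v+w+B\big(a\sin(n\cdot x/\epsilon)\,e_1\otimes e_1\big)
$$
belong to $\mathcal N$. If $\Phi_\tau(v+w-B\mathcal R)$ is defined, Lemmas 5.2 and 2.2 show that the solutions with these data exist on $[0,\tau]$ and converge to it at time $\tau$. In either case $v+w-B\mathcal R\in\mathcal N$. Hence $v-B\mathcal R\in\mathcal N'$.

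By Step 1, $\mathcal N'$ is invariant under adding $B(\varphi\,\xi\otimes\xi)$ for any $\varphi\in C_c^\infty$. The directions of $\xi$ fill an open subset of the sphere, so the matrices $\xi\otimes\xi$ span all symmetric matrices. Therefore $\mathcal N'$ contains $BS$ for every symmetric $S\in C_c^\infty$.

These fields are dense in $H^\infty_\sigma$. Indeed, if $v$ is divergence-free and $\hat v\in C_c^\infty(\mathbb R^3\setminus\{0\})$, then $v=BS$ for the symmetric Schwartz field $S=\nabla\Delta^{-1}v+(\nabla\Delta^{-1}v)^{\mathsf T}$. We conclude that $\mathcal N=H^\infty_\sigma$, which is (1.2).

**Step 4: Conclusion.** The sets $\mathcal D_\tau$ decrease as $\tau$ increases. Iterating (1.2) shows that they are all equal. Every $v\in H^\infty_\sigma$ is the limit of $\Phi_\tau v\in\mathcal D_\tau=\mathcal D_T$ as $\tau\to0$. Hence $\mathcal D_T=H^\infty_\sigma$.

Finally, compactly supported divergence-free fields are dense in $H^\infty_\sigma$. By continuity of $\Phi_T$, the initial data may be chosen in $C_c^\infty$. $\square$

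### 7.2. Proof of Theorem 1.3

We use the standard Mittag-Leffler argument. Let $d$ be a complete metric on $H^\infty_\sigma$, and fix $v$ and $\delta>0$. We construct solutions $u_j$ on $[-j,0]$, starting from $u_0(0)=v$.

Suppose $u_j$ is given. By Theorem 1.1, there is a solution on $[-j-1,-j]$ whose final value is arbitrarily close to $u_j(-j)$. By continuous dependence, we may choose it so that it extends to a solution $u_{j+1}$ on $[-j-1,0]$ with
$$
\sup_{-j\le t\le0}d\big(u_{j+1}(t),u_j(t)\big)\le2^{-j-1}\delta.
$$
The sequence converges uniformly on compact time intervals. Its limit is a solution $u\in C((-\infty,0];H^\infty_\sigma)$ with $d(u(0),v)\le\delta$.

Now choose $v\ne0$ small in $\dot H^{1/2}$, and take $\delta$ small. Then $u(0)\ne0$, and by the Fujita–Kato theorem [FK] the solution extends smoothly to all positive times. $\square$
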